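\documentclass[11pt]{amsart}
\usepackage{amssymb}
\usepackage[margin=1in]{geometry}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\DeclareMathOperator{\Ell}{Ell}
\DeclareMathOperator{\Res}{Res}
\DeclareMathOperator{\Coeff}{Coeff}
\DeclareMathOperator{\SW}{SW}
\DeclareMathOperator{\Eu}{Eu}
\DeclareMathOperator{\RHom}{RHom}
\DeclareMathOperator{\ch}{ch}
\DeclareMathOperator{\vd}{vd}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\av}{av}
\newcommand{\C}{\mathbb C}
\newcommand{\cO}{\mathcal O}
\newcommand{\cE}{\mathcal E}
\newcommand{\cF}{\mathcal F}
\newcommand{\cI}{\mathcal I}
\newcommand{\cL}{\mathcal L}
\newcommand{\cQ}{\mathcal Q}
\newcommand{\cR}{\mathcal R}
\newcommand{\cB}{\mathcal B}
\newcommand{\ba}{\mathbf a}
\newcommand{\f}{\mathbf f}
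\newcommand{\brho}{\boldsymbol\rho}
\newcommand{\q}{\mathfrak q}
\newcommand{\ii}{\mathrm i}
\newcommand{\eu}{\mathsf c}
\newcommand{\g}{\mathsf g}
\newcommand{\oW}{\overline W}

\title{Refined Verlinde formulas in all ranks for sheaves on surfaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We compute the virtual elliptic genus, with values in an arbitrary determinant line bundle, of moduli spaces of stable sheaves of any rank on any surface with $b_1=0$ and $p_g>0$. The answer is written in terms of Seiberg--Witten invariants and one theta function of genus two. In rank one it holds for all surfaces and determines the two unknown series in G\"ottsche's refined Verlinde formula.
\end{abstract}

\maketitle

\section{Introduction}

Let $S$ be a smooth projective complex surface. Two well-known generating functions are attached to its Hilbert schemes of points. One is the Verlinde series of \cite{EGL}, formed by the numbers $\chi(S^{[n]},\mu(L)\otimes E^r)$. The other is the product formula for the elliptic genera \cite{DMVV,BL}. G\"ottsche \cite{Go} combined the two by studying $\Ell(S^{[n]},\mu(L)\otimes E^r)$. He found the generating function for $r=0$. For general $r$ he found it up to two unknown series $A_r,B_r$, which occur with the exponents $LK_S$ and $K_S^2$. In higher rank he treated K3 surfaces.

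In this paper we determine $A_r$ and $B_r$, and we extend the formula to sheaves of arbitrary rank on all surfaces with $b_1=0$ and $p_g>0$. We first introduce the series that appear. Write $K=K_S$, $\chi=\chi(\cO_S)$, $y=e^m$, and
\[
\theta(x)=(e^{x/2}-e^{-x/2})\prod_{n>0}\frac{(1-q^ne^x)(1-q^ne^{-x})}{(1-q^n)^2},\qquad
\Theta(x,W)=\sum_{n\in\mathbb Z}(-W)^nz^{n(n-1)/2}\theta(x+nm).
\]
Let $W(x)=\theta(x)/\theta(x+m)+O(z)$ be the solution of $\Theta(x,W)=0$, and put $\overline W(x)=zW(x-m)$. All functions are expanded first in $z$ and then at $x=0$, and $\Res$ is the residue at $x=0$. Let $g(x)$ be the primitive of $z\partial_z\log W$ without constant term. Put $\psi(x)=g(x)-g(-x)-x$ and
\[
\Omega_0(x,\xi)=\partial_x\log\frac{\Theta\big(\xi-x-\frac m2,-W(\xi)/W(x)\big)}{\Theta\big(\xi-x-\frac m2,-\oW(\xi)/W(x)\big)},\qquad
\Omega(x,\xi)=\frac{\Omega_0(x,\xi)-\Omega_0(x-m,\xi)}2 .
\]

Now fix $r$ and a rank $s\ge1$. Put $\zeta=e^{\pi\ii/s}$ and
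\[
W_*=We^{\frac rsg(x)},\quad \oW_*=\oW e^{\frac rs(x+g(-x))},\quad
\Pi=\frac s4\log\frac{-W_*\oW_*}{z},\quad T=(\oW_*/W_*)^{1/2},
\]
where $T$ has leading term $-\ii\theta(m)z^{1/2}/x$. For a tuple $\ba=(a_1,\dots,a_{s-1})$ of Seiberg--Witten basic classes put $\SW(\ba)=\prod\SW(a_j)$. Define $D_j$ for $j\in\mathbb Z/2s$ by $D_0=D_s=K/2$ and $D_j=K-a_j$, $D_{-j}=a_j$ for $0<j<s$. With products of classes read as intersection numbers, and $0^0=1$, let
\begin{align*}
C_\ba(w_1,\dots,w_{s-1})&=\prod_{0<j\le k<s}\ \prod_{\epsilon,\epsilon'=\pm1}(1-w_j^{\epsilon}w_k^{\epsilon'})^{D_{\epsilon j}D_{\epsilon'k}},\\
\cL_\ba(x)&=K\,\Pi+\sum_{j\in\mathbb Z/2s}D_j\log(1-\zeta^jT),\\
\cQ_\ba&=\Res_x\Res_\xi\,\cL_\ba(x)\,\Omega(x,\xi)\,\cL_\ba'(\xi)\,d\xi\,dx+K\Res\Pi\,d\cL_\ba .
\end{align*}
We write $\cQ_\circ$ for $\cQ_\ba$ in the case $s=1$, $r=0$. Finally, for $f=\sum c_{k,n}q^ky^n$ let $\mathbf L^{(j)}(f,z)=\prod_{l>0,k,n}(1-z^lq^ky^n)^{l^jc_{lk,n}}$, and put
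\[
\mathbf G=\mathbf L^{(2)}(-\theta(m)^2,z),\qquad J=1+\frac{r^2}{s^2}\,z\partial_z\log\mathbf G .
\]

\begin{theorem}\label{main}
Assume $b_1(S)=0$, and $p_g(S)>0$ if $s>1$. Suppose that the Gieseker moduli space $M=M^H_S(s,c_1,c_2)$ contains no strictly semistable sheaves, and let $\vd$ be its virtual dimension. Put $\gamma_\ba=\zeta^{2\sum_jja_jc_1}C_\ba(\zeta,\dots,\zeta^{s-1})$. Then $\Ell^{\rm vir}(M,\mu(L)\otimes E^r)$ is the coefficient of $p^{\vd/2}$ in
\[
s^{2-\chi}\,\frac{\mathbf G^{\frac12(L^2+r^2\chi/s^2)}\,J^{K^2/8-\chi/2}}{\mathbf L^{(0)}(\Ell(S),z)}
\sum_\ba\SW(\ba)\,\gamma_\ba\exp\Big(L\Res\psi\,d\cL_\ba+\cQ_\ba-\cQ_\circ\Big),
\]
where $p=z\,\mathbf G^{r^2/s^2}$.
\end{theorem}

For a K3 surface only $\ba=0$ occurs, and we get the formula of \cite{Go}. For $s=1$ the tuple $\ba$ is empty. As $A_r$ and $B_r$ are universal, this completes the refined Verlinde formula for Hilbert schemes on every surface.

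\begin{corollary}
Take $s=1$ and put $\cL_r=\Pi+\frac12\log(1-\oW_*/W_*)$ and
\[
\cQ_r=\Res_x\Res_\xi\cL_r(x)\Omega(x,\xi)\cL_r'(\xi)\,d\xi\,dx+\Res\Pi\,d\cL_r.
\]
The series of \cite[Theorem 1.3]{Go} are
\[
A_r=\exp(\Res\psi\,d\cL_r),\qquad B_r=B_0\,J^{1/8}\exp(\cQ_r-\cQ_0),
\]
where $B_0$ is the factor of $\mathbf L^{(0)}(\Ell(S),z)^{-1}$ with exponent $K^2$.
\end{corollary}

At $q=0$ both statements become formulas for the normalized $\chi_{-y}$-genus. By the triple product identity, $W$ is then determined by
\[
e^x=\prod_{n>0}\frac{(1-z^{n-1}y^{-1/2}W)(1-z^ny^{1/2}/W)}{(1-z^{n-1}y^{1/2}W)(1-z^ny^{-1/2}/W)} .
\]

For the unrefined Verlinde series in rank one, the factor for $LK$ was found by G\"ottsche and Mellit \cite{GM}. Their conjecture for the factor for $K^2$ was recently proved by Li, Liu and Shi \cite{LLS}. In higher rank there are conjectures for several specializations of our invariants \cite{GK1,GK2,GKW}. For $s=2$, $r=0$ they have the form of infinite products. We do not convert our residues into that form.

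The proof evaluates all descendant integrals (Sections 3 and 4) and then inserts the elliptic class (Sections 5 and 6). It borrows the following ideas. The recursion in rank one is a form of Nekrasov's Dyson--Schwinger equations \cite{Nek}, and a version of it appears in \cite{LLS}. Its solution is modelled on $\beta$-ensembles \cite{ZW,Ch}. Applying the residue theorem to Mochizuki's formula is the method of \cite{GNY} in rank two. The vanishing that it needs is the superconformal simple type condition of \cite{MMP}, and the shape of the answer in higher rank was predicted in \cite{MM}. The curve $\Theta=0$ is the Seiberg--Witten curve of \cite{HIV,BH}. The passage from $W$ to $W_*$ imitates Krein's method for convolution equations on an interval.

\section{Background material}

From now on $b_1(S)=0$. We put $\mathbb H=H^*(S,\C)$, graded by complex degree, and identify its top degree part with $\C$. Let $h=K/2$ and $\eu=c_2(S)$, so that $\operatorname{td}(S)=1-h+\chi$ and $12\chi=K^2+\eu$. It suffices to prove Theorem \ref{main} for $0<|q|<1$ and generic $m\in\C$.

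\subsection{Descendants and elliptic genus}
Let $\cE$ be a rational $K$-theory class on $X\times S$, and let $\f=f_0+f_1+f_2\in\mathbb H[[x]]$, with $f_i$ of degree $i$. Substituting $k!\ch_k(\cE)$ for $x^k$ and integrating over $S$ gives the descendant $\tau_\f(\cE)\in H^*(X)$. It depends only on
\[
V=-f_0'',\qquad N=hV-f_1',\qquad F=f_2+\chi V .
\]
By Grothendieck--Riemann--Roch, the triple $(V,0,0)$ gives $-\sum V(\omega)$, where $\omega$ runs over the Chern roots of $R\Gamma(S,\cE)$.

On $M\times S$ we normalize the (possibly twisted) universal sheaf $\cE$ by $c_1(\cE)=c_1$, and put $\mathbb E=\cE(-c_1/s)$. The determinant line bundles of \cite{Go} satisfy
\begin{equation}\label{det}
c_1(\mu(L)\otimes E^r)=\tau_\f(\mathbb E),\qquad \f=-rx^3/6-(L-rh)x^2/2 .
\end{equation}
By virtual Riemann--Roch \cite{FG}, $\Ell^{\rm vir}(M,\mu(L)\otimes E^r)$ is the integral over $[M]^{\rm vir}$ of $e^{\tau_\f(\mathbb E)}$ times the multiplicative class of $T^{\rm vir}=-\RHom(\cE,\cE)_0$ attached to $x\theta(x-m)/\theta(x)$.

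\subsection{Mochizuki's formula}
Let $p_g>0$. We use Seiberg--Witten invariants in Mochizuki's convention, and the following facts \cite{FM,DKO,CK}. There are finitely many basic classes. They satisfy $a^2=aK$ and $\SW(K-a)=(-1)^\chi\SW(a)$. For a minimal surface, $\sum\SW(a)e^a$ equals
\begin{itemize}
\item $1$ if $S$ is a K3 surface,
\item $1+(-1)^\chi e^K$ if $S$ is of general type,
\item $(1-e^{\mathfrak f})^{\chi-2}\prod_i(1-e^{\mathfrak f})/(1-e^{\mathfrak f_i})$ if $S$ is elliptic, with fibre $\mathfrak f$ and reduced multiple fibres $\mathfrak f_i$.
\end{itemize}
A blowup with exceptional class $\varepsilon$ multiplies this sum by $1+e^\varepsilon$.

We define linear forms $\langle\ \rangle_{s,c_1,n}$ on polynomials $P$ in the descendants; $n$ plays the role of $\chi(\cE)$. Let $I_k$ be the universal ideal sheaf on $S^{[k]}\times S$. For $s=1$ we integrate $P(I_k(c_1))$ over $S^{[k]}$, with $k=\chi(\cO(c_1))-n$. For $s>1$ we put
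\begin{multline}\label{moch}
\langle P\rangle_{s,c_1,n}=-\frac s{s-1}\Coeff_{t^{-n}}\sum_a\SW(a)\sum_{k\ge0}\int_{S^{[k]}}c_k(\cO(a)^{[k]})\\
\times\Big\langle P(\cB\oplus\cB')\,\frac{\Eu\RHom(\cB,\cB')\,\Eu\RHom(\cB',\cB)}{\Eu R\Gamma(\cB'e^t)}\Big\rangle_{s-1,\,c_1-a,\,n-\chi+k}.
\end{multline}
Here $t$ is an equivariant parameter, $\Eu$ is the Euler class, $\cB=I_k(a)e^{-t}$, and $\cB'=\cE'e^{t/(s-1)}$ with $\cE'$ the sheaf of rank $s-1$. The following is Mochizuki's iterated residue formula, written recursively.

\begin{theorem}[{\cite[Theorem 7.5.2]{Mo}}, see also {\cite[Section 2]{GK2}}]\label{mochthm}
Let $s>1$ and let $M$ be as in Theorem \ref{main}. After tensoring the sheaves by a sufficiently high power of $H$, we have $\int_{[M]^{\rm vir}}P=\langle P\rangle_{s,c_1,\chi(\cE)}$ for every polynomial $P$ in the $\tau_\f(\mathbb E)$.
\end{theorem}

\subsection{Local generating functions}
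Write $\f=\sum t_kx^k$ with $t_k\in\mathbb H$. We call $Z(\f)$ \emph{local} if it is a constant times $\exp\int_S\cF(\f)$, where $\cF=\cF_0+\cF_1+\cF_2$ is a power series in the $t_k$ with coefficients in $\mathbb H$. The derivative $\cF'$ is an $\mathbb H$-valued linear form $\brho=\rho_0+\rho_1+\rho_2$ on $\C[[x]]$.

Inserting $k!\ch_k(\cE)$ into $\langle e^{\tau_\f}\rangle$ is an $\mathbb H$-valued derivation $\hat p_k$. For a series $\mathcal G$ in the $t_k$ we have $\hat p_k\int_S\mathcal G=\partial_k\mathcal G$. We also have $\hat p_k\mathcal G=\eu\,\partial_k\mathcal G$, because the diagonal of $S\times S$ has self-intersection $\eu$. Since $\eu^2=0$, a local $Z$ satisfies
\begin{equation}\label{wick}
A(\hat p)Z=\big(A(\cF')+\tfrac\eu2\tr(A''\cF'')\big)Z
\end{equation}
for every function $A$.

\begin{lemma}\label{gauss}
Let $\cI=\cI_0+\cI_1+\cI_2$ be a quadratic form with coefficients in $\mathbb H$. The operator $\exp(\epsilon\int_S\cI(\hat p))$ sends $\exp\int_S\cF$ to
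\[
\det(1-\epsilon\cI_0''\cF_0'')^{-\eu/2}\exp\int_S\big(\cF(\f+\mathbf u)-\brho(\mathbf u)+\epsilon\cI(\brho)\big),
\]
evaluated at the critical point $\mathbf u=\epsilon\cI'(\brho)$, $\brho=\cF'(\f+\mathbf u)$.
\end{lemma}

\begin{proof}
By \eqref{wick} we have to solve $\partial_\epsilon\mathcal G=\cI(\mathcal G')+\frac\eu2\tr(\cI''\mathcal G'')$. The critical value solves the Hamilton--Jacobi equation obtained by omitting the trace, and its Hessian is $\cF''(1-\epsilon\cI''\cF'')^{-1}$. As $\f+\mathbf u$ is constant along the characteristics, the determinant accounts for the trace.
\end{proof}

In our applications $\cF$ is a linear function plus a power series without constant term in a counting variable. Each coefficient of this series is a polynomial in finitely many Taylor coefficients of $\f$, times an exponential of one of them. So the critical point is unique, the determinant converges formally, and we may put $\epsilon=1$.

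\section{The case of rank one}

\subsection{The generating function}
We define the expected answer in every rank $s$. Let $\q$ be a variable and $\lambda$ a root of $(-\lambda^2)^s=\q$. Put $\mathcal A=\C((x))((\lambda))$ and $\cR=\C[[x]]((\lambda))$. For $b,\Lambda\in\lambda\C[[\lambda]]$ with $\Lambda\ne0$, define $w=(x+O(\lambda))/\Lambda$ and $\sigma$ by
\[
x=b+\Lambda(w+w^{-1}),\qquad\sigma=\Lambda(w-w^{-1}).
\]
Every $A\in\mathcal A$ has an expansion $\sum A_{(k)}w^k$. We put
\begin{gather*}
A^+(w)=\sum_{k>0}A_{(k)}w^k,\qquad A_e=A^+(1)+A^+(-1),\\
[A,B]=\sum_{k>0}kA_{(k)}B_{(k)},\qquad OA=A^+(w)-A^+(1/w).
\end{gather*}
The involution $\bar A(w)=A(1/w)$ of $\cR\oplus\sigma\cR$ is $1$ on $\cR$ and $-1$ on $\sigma\cR$. The operator $O$ projects onto $\sigma\cR$ along the series without positive powers of $x$. The pairing $\Res A\,dB$ vanishes on each of $\cR$, $\sigma\cR$ and $\ker O$. Hence, for $\ell,\nu\in H^2(S)\otimes\mathcal A$,
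\begin{equation}\label{Q}
\cQ(\ell,\nu):=\Res\big(O(\ell+\nu)+\nu\big)d(\ell+\nu)=\Res\big(O\ell\,d\ell+2\,O\nu\,d\ell+O\nu\,d\nu\big).
\end{equation}

Given $\f$, determine $b$ and $\Lambda$ by $\Lambda=\lambda e^{V_{(0)}/2s}$ and $sb=\Lambda V_{(1)}$. Put
\[
Y=\Lambda^sw^se^{V^+(1/w)},\quad \delta=s\log w-\tfrac12OV,\quad T=e^{-\delta/s},\quad J_V=s^{-2}\prod_{w=\pm1}w\partial_w\delta .
\]
Then $Y\bar Y=\lambda^{2s}e^V$ and $Y/\bar Y=e^{2\delta}$, and $\log(Y/x^s)$ involves only the powers $x^{-k}$ with $k\ge2$. Let $\rho(A)=\Res A\,d\log Y=sA_{(0)}-[A,V]$. With $\ell=\sum_jD_j\log(1-\zeta^jT)$ and $\nu=f_1'/2$ we define
\[
Z^\circ_\ba(\f)=(\lambda/\Lambda)^\chi\,J_V^{K^2/8-\chi/2}\exp\big(\cQ(\ell,\nu)+\rho(f_2+\tfrac\chi2V)\big).
\]

\begin{lemma}\label{local}
$Z^\circ_\ba$ is local. We have $\rho_0=\rho$, $\cF_0''(A,B)=-[A',B']$, and $\rho_1(A)=-\Res A'\,d\Phi$ with $\Phi=(O-1)(\ell+\nu)$.
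\end{lemma}

\begin{proof}
Vary $f_0$ by $\dot f$ at fixed $x$. Then $\dot\delta\in\sigma^{-1}\cR$ and $\dot\delta-\dot f''/2=\dot Y/Y$, so $\dot\delta=\frac12(O\dot f')'$. Thus $\dot\rho(A)=-\Res A'\dot\delta\,dx=-[A',\dot f']$. This is symmetric, so $\rho=\cF_0'$ for some $\cF_0$, and $\frac12\cF_0''(f_1,f_1)=\Res O\nu\,d\nu$.

The function $\cF_1=2s\Res(\int_0^T\ell\,dT/T)\,dx$ has variation $-2\Res\ell\dot\delta\,dx=\Res O\dot f'\,d\ell$. This gives the middle term of \eqref{Q}. For $\cF_2$ we take $\log Z_\ba^\circ(f_0)$. The formula for $\rho_1$ follows by differentiating \eqref{Q} in $f_1$.
\end{proof}

\begin{proposition}\label{rank1}
For $s=1$ we have $\sum_k\q^k\int_{S^{[k]}}e^{\tau_\f(I_k)}=Z^\circ(\f)$.
\end{proposition}

\begin{proof}
Put $\mathsf Y_k(x)=\sum_j(-1)^jc_j(I_k)x^{1-j}$. The nested Hilbert scheme $S^{[k,k+1]}$ is a projectivization over both $S^{[k]}\times S$ and $S^{[k+1]}\times S$; see \cite[Section 1]{EGL} and \cite[Section 2]{Neg}. Let $\omega$ be the class of the line bundle $I_k/I_{k+1}$. The two pushforwards of $(x-\omega)^{-1}$ are $1/\mathsf Y_k(x)$ and the polar part of $\mathsf Y_{k+1}(x+K)$. By Grothendieck--Riemann--Roch for the diagonal,
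\[
\tau_\f(I_{k+1})-\tau_\f(I_k)=\mathbf V(\omega+h),\qquad \mathbf V=-\big(1+\tfrac{K^2-2\eu}{24}\partial_x^2\big)\f'' .
\]
Therefore the insertion of
\begin{equation}\label{loop}
\mathsf Y(x+h)+\lambda^2e^{\mathbf V(x)}/\mathsf Y(x-h)
\end{equation}
into the generating function has no pole in $x$. The coefficient of $x^{-1}$, integrated over $S$, expresses $(k+1)\int_{S^{[k+1]}}e^{\tau_\f}$ by integrals over $S^{[k]}$. The constant terms of the two sides of the proposition agree. So it suffices to show that $Z^\circ$ has the same property, and by locality we may assume $\f=f_0$.

By \eqref{wick} and Lemma \ref{local}, $\mathsf Y^{\pm1}$ acts on $Z^\circ$ as $e^{\pm\phi}(1+\eu B/2)$. Here $\phi=\log Y+\phi_1+\phi_2$ is $\brho(\log(x-\cdot))$, with $\phi_1=(O\ell-\ell)'$, and $B=-\Lambda^2/\sigma^4$. Up to a unit without pole, \eqref{loop} becomes $e^{h\hat\delta'}(1+\eu B/2)\cosh\hat\delta$, where
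\[
\hat\delta=\delta+\phi_1+\delta_2,\qquad\delta_2=\phi_2+\tfrac{h^2}2(\log Y)''-\tfrac{K^2-2\eu}{48}V''.
\]
Its part of degree $0$ is $\cosh\delta\in\cR$. Since $\ell'=h\delta'e^{-\delta}/\sinh\delta$, its part of degree $1$ is $(O\ell+h\delta)'\sinh\delta$, which has no pole. The part of degree $2$ is
\[
(\delta_2+h\phi_1\delta')\sinh\delta+\tfrac12\big(\phi_1^2+2h\phi_1'+h^2\delta'^2+\eu B\big)\cosh\delta .
\]
We show that its product with any $\alpha\in\cR$ has residue zero. Choose a variation with $\frac12O\dot f'=\alpha\sinh\delta$, and put $\beta=\alpha\cosh\delta$. Then $\dot\cF_2=-2\Res\alpha\phi_2\sinh\delta\,dx$, and after integration by parts the claim reads
\begin{equation}\label{claim}
\dot\cF_2=\Res\big(\beta\phi_1^2-2h\alpha'\phi_1\cosh\delta+h^2\beta\delta'^2+\eu\beta B\big)dx+\tfrac{K^2}8\rho(\dot V)-\tfrac{K^2-2\eu}{24}\dot\rho(V).
\end{equation}

Put $\nabla A=\dot A-\beta A'$. Then $\nabla\delta=\alpha'\sinh\delta$, so $\nabla$ preserves $\sigma\cR=\cR\sinh\delta$. It also follows that the branch points $x_\pm=b\pm2\Lambda$ move with velocity $-\beta(x_\pm)$. Let $\av A=\frac12(A(x_+)+A(x_-))=\Res A\,\delta'\coth\delta\,dx$ for $A\in\cR$.

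Write $o=O\ell$ and $Q=-\Res o\,d\ell=\Res\ell\phi_1\,dx$. We have
\[
\Res\ell\dot\phi_1\,dx=\Res o\dot\phi_1\,dx=\Res o'(\dot\ell-\dot o)\,dx=\Res o'(\dot\ell-\beta o')\,dx.
\]
Hence $\dot Q=\Res(2\phi_1\nabla\ell-\beta\phi_1^2+\ell'\nabla\ell)\,dx$, where $\nabla\ell=h\alpha'e^{-\delta}$. Adding $\dot Q$ to the first two terms of \eqref{claim} gives
\[
\Res h\alpha'(e^{-\delta}\ell'-2\phi_1\sinh\delta)\,dx=\Res h\alpha'e^\delta\ell'\,dx=h^2\av(\alpha'\cosh\delta).
\]
Next, using $\delta=\log Y-V/2+\text{const}$ and the partial fractions of $B$,
\begin{gather*}
\av(\beta'-\alpha'\cosh\delta)=\Res\beta\delta'^2dx=\Res\dot\delta\,d\delta=\tfrac12\big(\dot\rho(V)-\rho(\dot V)\big),\\
\Res\beta B\,dx=-\tfrac18\big(\av\beta'+\dot\Lambda/\Lambda\big).
\end{gather*}
Finally $\Sigma=\sinh^2\delta$ satisfies $\nabla\Sigma=2\alpha'\cosh\delta\cdot\Sigma$ and $\Sigma'(x_+)\Sigma'(x_-)=-J_V^2/\Lambda^2$. Differentiating the first relation at $x_\pm$ gives
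\[
\dot J_V/J_V-\dot\Lambda/\Lambda=\av(\beta'+2\alpha'\cosh\delta)=3\av\beta'-\dot\rho(V)+\rho(\dot V).
\]
So the right side of \eqref{claim} equals
\[
-\dot Q+\big(\tfrac{K^2}8-\tfrac\chi2\big)\dot J_V/J_V-\chi\dot\Lambda/\Lambda+\tfrac\chi2\big(\rho(\dot V)+\dot\rho(V)\big),
\]
which is the variation of $\cF_2=\log Z^\circ(f_0)$.
\end{proof}

\subsection{A second form}
Let $s$ be arbitrary again. For $j\in\mathbb Z/2s$ let $w_j=\zeta^j+O(\lambda)$ be the solution of $\zeta^jT=1$. Then $w_{-j}=1/w_j$, $w_0=1$ and $w_s=-1$. Define $u\in\cR$ and $G$ by
\begin{equation}\label{u}
Y-\bar Y=\Lambda^sw^se^u\prod_{j\in\mathbb Z/2s}(1-w_j/w),\qquad G=Ku-N .
\end{equation}
Put $d=c_1^2-sc_1K+(s^2+1)\chi$, which equals $\vd+2s\chi(\cE)$, and
\begin{align}
\Psi_\ba&=(-1)^{\chi(\cO(c_1))+\binom s2\chi}\,C_\ba(w_1,\dots,w_{s-1})\prod_{0<j<s}w_j^{c_1(2a_j-K)}(w_j^{-1}-w_j)^{-\chi},\notag\\
\begin{split}
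Z_\ba(\f)&=\Lambda^{-d}\,\Psi_\ba\exp\Big(-\tfrac12[G,G]+c_1G_{(0)}+\sum_{j\in\mathbb Z/2s}D_jG^+(w_j)+\rho(F)\\
&\hspace{9em}+\chi\big(\tfrac12[V,V]+\tfrac12V_e-u_e-u_{(0)}\big)\Big).
\end{split}\label{star}
\end{align}

\begin{lemma}\label{convert}
$Z_\ba(\f)=(-\ii\lambda)^{-d}s^{-\chi}\gamma_\ba\,Z^\circ_\ba(\f(x+c_1/s))$.
\end{lemma}

\begin{proof}
As $\prod_{0<j<s}(\zeta^{-j}-\zeta^j)=(-\ii)^{s-1}s$, the constant is the value of $\Lambda^{-d}\Psi_\ba$ at $\Lambda=\lambda$, $w_j=\zeta^j$. Put
\[
\g_j=\log\frac{1-\zeta^jT}{1-w_j/w},\qquad \g=\sum_j D_j\g_j .
\]
We have $\sum\g_j=u-V^+(1/w)$ and $\g_{-j}=\bar\g_j+OV/2s+\text{const}$. Therefore $G=\g+\bar\g+2\nu+\text{const}$. We insert $\ell=\g+\sum D_j\log(1-w_j/w)$ into the first form of \eqref{Q}, and use $\Res A\,d\log(1-w_j/w)=A^+(w_j)$. This gives
\[
\cQ(\ell,\nu)=-\tfrac12[G,G]+\sum D_j(G-\bar\g)^+(w_j)+\tfrac12\Res\g\,d\bar\g .
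\]
Since $\ell$ is a power series in $T$ without constant term,
\begin{align*}
0&=\Res\ell\,d\Big(\sum D_{-j}\log(1-\zeta^jT)-sK\log T\Big)\\
&=\sum D_j\big(\g^+(w_{-j})+\g_{(0)}-\bar\g^+(w_j)\big)+\Res\g\,d\bar\g .
\end{align*}
Thus
\[
\cQ(\ell,\nu)=-\tfrac12[G,G]+\sum_jD_jG^+(w_j)-\tfrac12\sum_{j,k}D_jD_k\,\g_k(w_{-j}).
\]
For $k\ne-j$ we have $e^{-\g_k(w_{-j})}=(1-w_jw_k)/(1-\zeta^{j+k})$, and these terms give $C_\ba(w_j)/C_\ba(\zeta^j)$. We have $D_jD_{-j}=0$ unless $j=0,s$, and those two terms give $J_V^{-K^2/8}$. By \eqref{u}, $J_V$ is a constant times $e^{2u_{(0)}+2u_e-V_e}\prod_{0<j<s}(w_j^{-1}-w_j)^2$. Together with $\rho(V)=sV_{(0)}-[V,V]$ this proves the case $c_1=0$.

Shifting $x$ by $c=c_1/s$ replaces $(N,F)$ by $(N+cV,\,F-cN+(hc-c^2/2)V)$. The identity $\Res\log(1-T^{2s})\,d\log T=0$ says that
\[
[u,V]-\tfrac12[V,V]-\tfrac12\sum_jV^+(w_j)=su_{(0)} .
\]
Also $(OV)(w_j)=2s\log(w_j/\zeta^j)$. So the shift adds to the exponent
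\[
c_1G_{(0)}+\sum_{0<j<s}c_1(2a_j-K)\log(w_j/\zeta^j)+(sc_1K-c_1^2)\log(\Lambda/\lambda).\qedhere
\]
\end{proof}

\section{The case of higher rank}

\begin{theorem}\label{desc}
Let $s=1$, or let $p_g>0$ and $n>(s-2)\chi$. Then
\[
\langle e^{\tau_\f}\rangle_{s,c_1,n}=\frac s2\Coeff_{\q^{-n}}\sum_{(-\lambda^2)^s=\q}\ \sum_\ba\SW(\ba)Z_\ba(\f).
\]
Consequently, for $M$ as in Theorem \ref{main}, $\int_{[M]^{\rm vir}}e^{\tau_\f(\mathbb E)}$ is the coefficient of $(-\ii\lambda)^{\vd}$ in $s^{2-\chi}\sum_\ba\SW(\ba)\gamma_\ba Z^\circ_\ba(\f)$.
\end{theorem}

The second statement follows from the first by Theorem \ref{mochthm} and Lemma \ref{convert}, because $\gamma_\ba$ depends only on $c_1$ modulo $s$. For $s=1$ the first statement follows from Proposition \ref{rank1} and Lemma \ref{convert}. We prepare an induction on $s$.

Add $\mathsf t=\log(x+t)$ to $V$, keeping $N$ and $F$ fixed. This corresponds to dividing the integrand by $\Eu R\Gamma(\cE e^t)$. Let $v$ be the small solution of $x(v)=-t$. Then $\mathsf t_{(0)}=\log(-\Lambda/v)$ and $\mathsf t^+=\log(1-vw)$. Hence $[\mathsf t,A]=-A^+(v)$ and $[\mathsf t,\mathsf t]=-\mathsf t_e$. In terms of the original $V$, the defining equations become
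\begin{equation}\label{curve}
\q e^{V_{(0)}}=(-\Lambda^2)^{s-1}\Lambda v,\qquad sb+\Lambda v=\Lambda V_{(1)},\qquad -t=b+\Lambda(v+v^{-1}),
\end{equation}
and
\begin{equation}\label{Yv}
Y=\Lambda^sw^{s-1}(w-v)e^{V^+(1/w)},\qquad\rho(A)=sA_{(0)}-[A,V]+A^+(v).
\end{equation}
So $Z_\ba$ turns into the series $\Xi_\ba$ obtained by evaluating \eqref{u} and \eqref{star} with \eqref{Yv} and multiplying by $e^{-\chi V^+(v)}$.

\begin{lemma}\label{curves}
Let $a^2=aK$, and define $x_*$ by $x_*=-\q e^{V(x_*)}$. Then the sum $\sum_k\q^{k-\chi}\int_{S^{[k]}}c_k(\cO(a)^{[k]})\,e^{\tau_\f(I_k(a))}$ equals
\[
H_a=(\q e^{V(0)})^{-\chi}\,e^{F(0)-aN(x_*)}\big(1-x_*V'(x_*)\big)^{a^2}.
\]
It is local, with $\rho_0(A)=A(0)$ and $\rho_1(A)=aA'(x_*)$.
\end{lemma}

\begin{proof}
We have $R\Gamma(I_k(a))=\chi-\cO(a)^{[k]}$. So the sum is the value at $t=0$ of $t^\chi\Xi$, for $s=1$ and $c_1=a$. By \eqref{curve}, $b$, $\Lambda v$ and $\Lambda^2/t$ lie in $\C[t][[\q]]$. At $t=0$ we find
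\[
\Lambda=0,\quad b=-\Lambda v=x_*,\quad e^{u_{(0)}}=1-x_*V'(x_*),\quad\Lambda^2/t=x_*e^{-u_{(0)}}.
\]
All brackets and all $A_e$ vanish there, while $A_{(0)}=A(x_*)$ and $A^+(v)=A(0)-A(x_*)$. This gives the formula. The variation of $x_*$ is proportional to $\dot f''(x_*)$, so the variation of $\rho_1(A)$ is symmetric in $A$ and $\dot f$. Locality follows.
\end{proof}

\begin{lemma}\label{regular}
Let $w_1,\dots,w_{s-1}$ be variables, and let $G^+$ be an $H^2(S)$-valued polynomial with nilpotent coefficients. Then
\[
\prod_{0<j<s}(w_j-w_j^{-1})^2\sum_\ba\SW(\ba)\Psi_\ba\exp\sum_{j\in\mathbb Z/2s}D_jG^+(w_j)
\]
is a symmetric polynomial in the $w_j+w_j^{-1}$.
\end{lemma}

\begin{proof}
The summands are invariant under permutations of the pairs $(w_j,a_j)$ and under $(w_j,a_j)\mapsto(w_j^{-1},K-a_j)$. So it suffices to exclude poles along $w_j=\pm1$ and $w_j=w_k$. Using $a_j^2=a_jK$, the coefficient of $\SW(\ba)$ depends on each single $a_j$ through a character of $H^2(S,\mathbb Z)$.

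Along $w_j=\pm1$ this character is $(-1)^{a_jK}$, and the remaining factor has order $K^2-\chi$. Each blowup lowers $K^2$ by one, and its factor $1+e^\varepsilon$ vanishes at this character. So we may assume that $S$ is minimal. If $S$ is elliptic, the factor $(1-e^{\mathfrak f})^{\chi-2}$ raises the order to at least $-2$. Otherwise $K^2-\chi\ge-2$; for general type this follows from $K^2\ge\max(1,2\chi-6)$.

Along $w_j=w_k$ the only singular factor is $(1-w_j/w_k)^{(a_j-a_k)^2}(-w_k/w_j)^{a_j(K-a_k)}$. Let $X$ be the set of exceptional classes that occur in exactly one of $a_j,a_k$. Then $(a_j-a_k)^2\ge-|X|$. Moving $\varepsilon\in X$ from $a_k$ to $a_j$ leaves $a_ja_k$ unchanged. It multiplies the summand by a function $\kappa_\varepsilon$ which does not depend on how the rest of $X$ is distributed, and which equals $-1$ on $w_j=w_k$. Summing over the distributions of $X$ produces $\prod_{\varepsilon\in X}(1+\kappa_\varepsilon)$, and this cancels the pole.
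\end{proof}

\begin{proof}[Proof of Theorem \ref{desc}]
Let $s>1$. We may assume that $\f$ is a polynomial with coefficients in the maximal ideal of an Artinian local $\C$-algebra $\Bbbk$. For fixed $\q\in\C^*$ the equations \eqref{curve} define $b,v,t\in\Bbbk[\Lambda^{\pm1}]$, and $v$ is a unit. The polynomial $(Y-\bar Y)/\sigma$ in $x$ is monic of degree $s-1$ modulo nilpotents. So it factors uniquely as in \eqref{u}, with $u\in\Bbbk[\Lambda^{\pm1}][x]$ nilpotent. By Lemma \ref{regular}, $\Xi=\sum_\ba\SW(\ba)\Xi_\ba$ is a rational function of $\Lambda$. We apply the residue theorem to $\Xi\,t^{n-1}dt$.

\emph{Step 1: there are no poles on $\C^*$.} Let a dot denote the derivative in $\Lambda$ at fixed $x$. On $\C^*$ the rational function $\sigma\dot Y/Y$ of $w$ has at most a simple pole, at $v$. It vanishes at $w=\infty$, because $\log(Y/x^s)=O(x^{-2})$ there. It equals $-\dot t$ at $w=0$, because $Y\bar Y=(-1)^s\q(x+t)e^V$. Hence
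\[
\sigma\dot Y=\dot t\,vY/(w-v).
\]
At $w=\pm1$ the right side is $\dot t$ times a unit. The left side is a multiple of $\partial_wY$, hence of $\prod_{0<j<s}(w_j+w_j^{-1}\mp2)$. Up to units and nilpotents these two products are $s\mp(s-1)v$, so they are coprime. Thus $\prod(w_j-w_j^{-1})^2$ divides $\dot t$. As $n\ge1$, the claim follows from Lemma \ref{regular}.

\emph{Step 2: the point $\Lambda=\infty$.} Here $v$ is small, and $t$ has a pole of order $2s$ modulo nilpotents. The equations are homogeneous if $x,b,t,\Lambda$ have weight $1$ and $\q$ has weight $2s-1$. So the expansions in $1/t$ agree with the formal expansions in $\q$. By construction, the $2s$ branches of $\Xi$ are the series $\sum\SW(\ba)Z_\ba$ with $V$ replaced by $V+\log t+O(1/t)$. The coefficient of $\q^{-n}t^{-n}$ in their sum is therefore $\Coeff_{\q^{-n}}\sum_{\lambda,\ba}\SW(\ba)Z_\ba(\f)$.

\emph{Step 3: the point $\Lambda=0$.} Here $v$ is large, and $t$ has a pole of order $2s-2$ modulo nilpotents. We identify the branches of $\Xi$ with the terms of \eqref{moch}. Since $n-\chi+k>(s-3)\chi$, the induction hypothesis applies to the inner bracket. Put $c_1'=c_1-a$ and $\ba=(\ba',a)$. We must apply the Euler classes in \eqref{moch} to the product $H_aZ_{\ba'}$, whose factors are translated to have centres $-t$ and $t/(s-1)$.

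By Serre duality and Grothendieck--Riemann--Roch, the numerator is
\[
(-1)^{c_1'(K-a)+(s-1)\chi+(s-1)\chi(\cB)+\chi(\cB')}\exp\int_S\cI,\qquad\cI=2\,\brho\otimes\brho'\big((\kappa+\chi\kappa'')(x'-x)\big).
\]
Here $\kappa''=\log$, and $\brho,\brho'$ belong to $\cB,\cB'$. The denominator adds $\mathsf t$ to $V$ in the second factor, and the variable signs add constants to $V$.

We apply Lemma \ref{gauss}. The determinant is $1$, because $\rho_0$ does not depend on $\f$. The critical value is the sum of the two shifted exponents minus $\cI$, and the terms containing $\rho_2$, $\rho_1'$ or $\rho_2'$ cancel in it. Writing the arguments as triples $(V,N,F)$, we get
\begin{multline}\label{glue}
(-1)^{c_1'(K-a)+(s-1)\chi}\,e^{-2\chi\varphi(-t)}\,H_a\big(V+\pi\ii(s-1)-2\varphi,\ N-K\varphi,\ F\big)\\
\times Z_{\ba'}\big(V+\pi\ii-\mathsf t,\ N-K\mathsf t+2a\mathsf n,\ F\big),
\end{multline}
where $\varphi(x)=\rho_0'(\log(\,\cdot-x))$ and $\mathsf n=\log(x-x_*)$.

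Let now $v$ be the large solution of $x(v)=-t$, so that $\mathsf t_{(0)}=\log(-\Lambda v)$ and $\mathsf t^+=\log(1-w/v)$. The equations for $b,\Lambda$ in the last factor are then exactly \eqref{curve}. Its function $Y$ is that of \eqref{Yv} divided by $x+t$. From here on $Y$ refers to \eqref{Yv}, so that $e^\varphi=(-1)^{s-1}Y/(x+t)$. The equation for $x_*$ becomes $Y=\bar Y$. Hence $x_*=x(\omega)$, where $\omega=w_{s-1}$ is the small root in \eqref{u}.

By Lemma \ref{curves} and the derivative of \eqref{u} at $x_*$, the first line of \eqref{glue} equals
\[
(-1)^{c_1'(K-a)}\,\frac{e^{F(-t)+aG(x_*)}}{(\q e^{V(-t)})^{\chi}}\Big[\Big(\frac{-\Lambda}\omega\Big)^{s-1}(1-\omega^2)\prod_{j=1}^{s-2}(1-\omega w_j)(1-\omega/w_j)\Big]^{a^2}.
\]
In the second line $u$ is replaced by $u+\mathsf n-\mathsf t$, and so $G$ is replaced by $G+(K-2a)\mathsf n$. We substitute this into \eqref{star}, using
\[
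\mathsf n_{(0)}=\log(-\Lambda/\omega),\quad\mathsf n^+=\log(1-\omega w),\quad[\mathsf n,A]=-A^+(\omega),\quad[\mathsf t,A]=-A^+(1/v).
\]
The terms involving $G,F,V,u$ combine to the exponential factors of $\Xi_\ba$, times $e^{-\chi V_{(0)}}$. Putting $n_j=(a-a_j)^2$, we find that \eqref{glue} is the product of those exponential factors, of $\Lambda^{-d'}\Psi_{\ba'}$ (formed for rank $s-1$ and $c_1'$), of
\begin{equation}\label{newfac}
(1-\omega^2)^{K^2-\chi}\prod_{j=1}^{s-2}(1-\omega w_j)^{K^2-n_j}(1-\omega/w_j)^{n_j},
\end{equation}
and of
\[
(-1)^{c_1'(K-a)}\Big(\frac{-\Lambda}\omega\Big)^{(s-1)a^2+c_1'(K-2a)}\Big(\frac{\omega v}{\q e^{V_{(0)}}}\Big)^\chi
=\frac{(-1)^{ac_1+sa^2}}{(-\Lambda^2)^{(s-1)\chi}}\Big(\frac\Lambda\omega\Big)^{sa^2+c_1(K-2a)-\chi}.
\]
By the definitions of $\Psi$ and $d$, the last expression times \eqref{newfac} is $\Lambda^{d'-d}\Psi_\ba/\Psi_{\ba'}$. So \eqref{glue} equals $\Xi_\ba$.

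It follows that $\langle e^{\tau_\f}\rangle_{s,c_1,n}$ is $-\frac s{s-1}\cdot\frac{s-1}2$ times the coefficient of $\q^{-n}t^{-n}$ in the sum of the branches of $\Xi$ at $\Lambda=0$. By Step 1 and the residue theorem, this coefficient is the negative of the one found in Step 2.
\end{proof}

\section{The theta divisor}

In this section $\mathcal A$ and $\cR$ are formed with $z^{1/2}$ in place of $\lambda$. Let $\mathcal P$ be the span of $\mathfrak z=\theta'/\theta$ and its derivatives. Put $\Delta A(x)=A(x)-\frac12\big(A(x+m)+A(x-m)\big)$. Reindexing the sum gives
\[
\Theta(x+m,zW)=-W^{-1}\Theta(x,W),\qquad\Theta(-x-m,1/W)=W^{-1}\Theta(x,W).
\]
Hence $\Theta(x,\oW)=0$ and $W(x)W(-x-m)=1$. In particular $W(-m/2)=-1$.

\begin{lemma}\label{theta}
There is a series $\Lambda(z)=-\ii\theta(m)z^{1/2}(1+O(z))$ such that the following hold for $b=0$ and $\Lambda=\Lambda(z)$.
\begin{enumerate}
\item Every power series in $x,W,z/W$ lies in $\cR\oplus\sigma\cR$, and the involution replaces $W$ by $\oW$.
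\item $W=\frac{\theta(x)}{\theta(x+m)}e^{\varphi(x)-\varphi(x+m)}$ for an even function $\varphi\in z\mathcal P[[z]]$.
\item $\frac12\log(W/\oW)-\log w$ and $\psi$ lie in $\sigma\cR$.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) In the variables $x$, $W$ and $W'=z/W$, the function $\Theta$ is a power series with linear part $x-\theta(m)(W-W')$. So $\C[[x,W,W']]/(\Theta)$ is generated by $1$ and $W$ over $\C[[x,z]]$. The two roots $W(x)$ and $\oW(x)$ define homomorphisms from this ring to $\mathcal A$. Thus they are the roots of one monic quadratic polynomial over $\C[[x,z]]$. By Weierstrass preparation and $\oW(x)=z/W(-x)$, its discriminant is a unit times $x^2-4\Lambda^2$, with $\Lambda$ as stated.

(2) Write $W=e^\eta\theta(x)/\theta(x+m)$. After division by $\theta(x)$, the equation for $\eta$ has elliptic coefficients with poles only at $0$ and $-m$. So the same holds for $\eta$. By (1), $\eta(x)+\eta(x-m)=\eta(x)-\eta(-x)$ has no pole at $0$. Hence $\eta=\varphi(x)-\varphi(x+m)+\text{const}$ with $\varphi$ even. The constant vanishes, since $\eta(-x-m)=-\eta(x)$.

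(3) By (1) we have $w\partial_w\log(W/\oW)\in\cR$. So the first claim holds up to a constant, and the constant is zero because $W=\oW$ at $w=1$. It follows that $\psi'=z\partial_z\log(W/\oW)$ lies in $\sigma^{-1}\cR$. Then $\psi\in\sigma\cR$, since $\psi$ is an odd function of $x$.
\end{proof}

By successive approximation in $z^{1/2}$, the space $\mathcal A$ is the direct sum of $\sigma\cR$, the constants and $\Delta\mathcal P((z^{1/2}))$. Let $\mathsf O$ be the projection onto $\sigma\cR$. Let $l_+$ and $l_-$ be the even and odd parts of $\log\frac{x\theta(x+m)}{\theta(m)\theta(x)}$. Then
\begin{equation}\label{kerO}
\ker\mathsf O=(1+C)\ker O,\qquad C\Phi(x)=-\Res_\xi l_+(x-\xi)\,d\Phi(\xi),
\end{equation}
because $(1+C)x^{-1}=\Delta\mathfrak z$ and $C$ commutes with $\partial_x$. Since $l_+$ is even, $\Res A\,dB$ vanishes on $\ker\mathsf O$. So \eqref{Q} also holds with $\mathsf O$ in place of $O$. By (2), $\psi+x$ lies in $\Delta\mathcal P[[z]]$, so $\mathsf Ox=-\psi$.

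\begin{lemma}\label{kernel}
For $A\in\mathcal A$ we have $(A-\mathsf OA)'(x)=\Res_\xi\Omega(x,\xi)\,dA(\xi)$.
\end{lemma}

\begin{proof}
Fix a generic $x$, and put $k(\xi)=\Theta(\xi-x-\frac m2,-W(\xi)/W(x))$. This vanishes at $\xi=x$ and at $\xi=-m/2$. So the coefficients of
\[
\frac{k(\xi)\,\theta(\xi+m)}{\theta(\xi-x)\,\theta(\xi+m/2)}
\]
are elliptic in $\xi$, with poles only at $0$ and $-m$. The leading coefficient has no pole and is a nonzero constant. Therefore $\kappa=\partial_x\log k$ is the sum of $\mathfrak z(x-\xi)$ and a series of elliptic functions of $\xi$ with poles only at $0$ and $-m$.

Write $A-\mathsf OA=\Delta B+\text{const}$. Put $\beta(\xi)=B'(\xi)-B'(\xi+m)$ and $\beta^*(\xi)=\beta(\xi-m)$. We apply the residue theorem to the elliptic part of $\kappa$, and $\Res B'(\xi)\mathfrak z(x-\xi)\,d\xi=B'(x)$ to the other part. This gives
\[
\beta(x)=\Res_\xi\big(\beta(\xi)\kappa(\xi)+\beta^*(\xi)\kappa(\xi-m)\big)d\xi .
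\]
By the quasi-periodicity of $\Theta$, the difference $\kappa(\xi-m)-\bar\kappa(\xi)$ is independent of $\xi$. Also $\beta^*$ has no residue, and $\beta+\beta^*$ and $\kappa+\bar\kappa$ lie in $\cR$. Finally $\kappa-\bar\kappa=\Omega_0(x,\cdot)$ lies in $\sigma\cR$. Hence
\[
\beta(x)=\tfrac12\Res_\xi(\beta-\beta^*)\Omega_0\,d\xi=\Res_\xi\Omega_0\,d(A-\mathsf OA)=\Res_\xi\Omega_0\,dA .
\]
The lemma follows, because $(\Delta B)'(x)=\frac12(\beta(x)-\beta(x-m))$.
\end{proof}

\section{The elliptic genus}

\begin{proof}[Proof of Theorem \ref{main}]
By Grothendieck--Riemann--Roch, the elliptic class of $T^{\rm vir}$ is $(-\theta(m))^{\vd}\exp\int_S\cI(\mathbb E)$, with
\[
\cI(\brho)=-\brho\otimes\brho\big((\partial^{-2}l_++h\,\partial^{-1}l_-+\chi\,l_+)(x-x')\big),
\]
where the primitives vanish at $0$. By Theorem \ref{desc} we must apply $\exp\int_S\cI(\hat p)$ to $Z^\circ_\ba$, evaluate at the $\f$ of \eqref{det}, put $\lambda=-\ii\theta(m)p^{1/2}$, and take the coefficient of $p^{\vd/2}$. We use Lemma \ref{gauss} and write $A*\rho=\rho(A(x-\cdot))$.

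\emph{The critical point in degree $0$.} The equation is $V=rx+2l_+*\rho$. Put $\rho(A)=s\Res A\,d\log W_*$ and $Y=\exp(\log*\rho)$. By Lemma \ref{theta}(2), up to a common additive constant,
\begin{align*}
s\log W_*&=\log Y-(l_++l_-)*\rho-s\log\theta(m),\\
s\log\oW_*&=-\log Y+(l_+-l_-)*\rho+rx+s\log(-z\theta(m)).
\end{align*}
So $\delta=\frac s2\log(W_*/\oW_*)=\frac s2\log(W/\oW)+\frac r2\psi$ satisfies
\[
\log Y=\delta+\tfrac12(rx+2l_+*\rho)+\tfrac s2\log(-z\theta(m)^2).
\]
By Lemma \ref{theta}(3) we have $\delta-s\log w\in\sigma\cR$. Moreover $\log(Y/\Lambda^sw^s)$ involves only negative powers of $w$. Comparing coefficients of $w$ shows that $Y$ and $\delta$ have the form of Section 3.1.

The centre of $\rho$ is $x_0=\rho(x)/s=r\kappa/s$, where $\kappa=-\Res g\,dx$. Translating the origin to $x_0$, we obtain the critical point, with
\[
\Lambda=\Lambda(z),\qquad p=ze^{r^2\kappa/s^2}.
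\]
Its function $T$ is the one of the introduction. The translation does not affect any of the residues below.

\emph{The critical point in degree $1$.} Up to a constant, $f_1$ and $\cI_1$ contribute to $\nu$ the term
\[
\nu_0=\tfrac12(rh-L)x-h\,l_-*\rho=K\Pi-\tfrac12Lx .
\]
By Lemma \ref{local}, $\cI_0$ contributes $C\Phi$. Thus $\ell+\nu_0+(1+C)\Phi=O(\ell+\nu)$, and \eqref{kerO} shows that $O(\ell+\nu)=\mathsf O(\ell+\nu_0)$. The terms of degree $1$ therefore contribute to the critical value
\[
\cQ(\ell,\nu_0+C\Phi)+\Res C\Phi\,d\Phi=\Res\big(\mathsf O(\ell+\nu_0)+\nu_0\big)d(\ell+\nu_0).
\]
By \eqref{Q} for $\mathsf O$, the relation $\mathsf Ox=-\psi$ and Lemma \ref{kernel}, this equals
\[
\tfrac12L^2\kappa+L\Res\psi\,d\cL_\ba+\cQ_\ba .
\]

\emph{The remaining factors.} The term $\cI_2(\rho)=-\chi\rho(l_+*\rho)$ cancels $\frac\chi2\rho(V)$, because $\rho$ is now centred. The form $\cF_0''$ depends only on $b$ and $\Lambda$, and $\cI_0$ is translation invariant. So the determinant is a function of $z$ that does not depend on $r$ or $s$. The same is true of $(\lambda/\Lambda)(z/p)^{1/2}$. The formula for $\delta$ shows that $J_V$ is such a function times a series $\tilde J$, which depends only on $z$ and $r/s$, is polynomial in $r/s$, and equals $1$ for $r=0$.

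We conclude that $Z_\ba^\circ$ is transformed into
\[
U\,(p/z)^{\chi/2}\,\tilde J^{K^2/8-\chi/2}\exp\big(\tfrac12L^2\kappa+L\Res\psi\,d\cL_\ba+\cQ_\ba\big),
\]
where $U$ depends only on $z$, $K^2$ and $\chi$.

It remains to identify $U$, $\kappa$ and $\tilde J$, and for this we take $s=1$. By \cite[Theorem 1.1]{Go}, the generating function for $r=0$ is $\mathbf L^{(0)}(\Ell(S),z)^{-1}$ when $L=0$, and its factor with exponent $L^2/2$ is $\mathbf G$. Hence $U=e^{-\cQ_\circ}/\mathbf L^{(0)}(\Ell(S),z)$ and $e^\kappa=\mathbf G$. By \cite[Theorem 1.3]{Go}, the generating function for a K3 surface and $L=0$ is $\mathbf G^{r^2}/(J\,\mathbf L^{(0)}(\Ell(S),z))$ for all $r\in\mathbb Z$. Hence $\tilde J=J$.
\end{proof}

\end{document}
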